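\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfv}{\mathsf{v}}
\newcommand{\sfw}{\mathsf{w}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

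\begin{document}

\title[Global solutions and axisymmetrization for the gSQG equation]{Global classical solutions and axisymmetrization near compactly supported vortices for the generalized surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid generalized SQG equation in the whole plane and in the unit disc, for every $\alpha\in(0,1)$. We consider compactly supported radial vortices with decreasing angular velocity, which are smooth except for a term $|x|^\beta$ at the center, where $1+\alpha<\beta<2$. For $m$ large, we prove that every small $m$-fold symmetric Gevrey perturbation of such a vortex generates a global classical solution. The velocity converges to a circular flow, and the temperature is wound into a spiral. The proof combines a cancellation in the resonant part of the nonlinearity with Gevrey estimates along a space-time scaling vector field. The latter replace the spatial Gevrey estimates that are usual in inviscid damping, and allow the shear to degenerate at the center.
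\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the long time behavior of classical solutions to the inviscid generalized surface quasi-geostrophic (gSQG) equation
\begin{equation}\label{gSQG}
\left\{\begin{array}{l}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad (t,x)\in[0,\infty)\times\mathbf D,\\
u=-\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,\\
\theta|_{t=0}=\theta_0 .
\end{array}\right.
\end{equation}
Here $\alpha\in(0,1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\mathbf D$ is either the plane $\RR^2$ or the unit disc $\DD$. In the disc we use the spectral powers of the Dirichlet Laplacian. This family, proposed in \cite{CFMR}, joins the Euler equation ($\alpha=0$) to the SQG equation ($\alpha=1$) of \cite{CMT}.

Classical solutions exist for a short time, see for instance \cite{CCCGW,CN}, but for $\alpha>0$ the conserved quantities are too weak to continue them. Singularities do form in the half-plane for a range of $\alpha$ \cite{KRYZ,Zl}, and in the plane for the forced equation with $\alpha\in(1,2)$ \cite{CDLM}. The solutions in \cite{HK,DEJ} create small scales, but those results do not decide whether they are global.

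Most known global solutions are of a special form. The first class consists of rigid motions. Rotating patches, or V-states, with $m$-fold symmetry were found by Burbea \cite{Bu} for the Euler equation, and in \cite{HH,CCG16} for the gSQG equation. In the disc they were constructed in \cite{DHHM} for $\alpha=0$ and by Hmidi, Xue and Xue \cite{HXX,HXX2} for $\alpha\in(0,1)$. Regular rotating and traveling solutions were obtained in \cite{CCG20,GS}. There are also quasi-periodic patches \cite{HHM,GIP}, and solutions converging exponentially to an unstable vortex \cite{CFMS}. All these results select particular initial data, and Remark 1.1 of \cite{HXX} points out that global existence near a radial vortex is open for general data. Small general perturbations are covered by \cite{CGI}, but there the steady state is a half-plane patch, $\alpha\in(1,2)$, and decay comes from dispersion along an infinite front.

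For a localized vortex the natural source of decay is inviscid damping. For the Euler equation, following the work of Mouhot and Villani \cite{MV} on Landau damping, nonlinear damping was proved by Bedrossian and Masmoudi \cite{BM} near the Couette flow. It was then established in a channel \cite{IJ1}, near monotone shear flows \cite{IJ3,MZ} and near a point vortex \cite{IJ2}. Gevrey regularity is essential in this theory \cite{DM}. For the linear theory of distributed vortices we refer to \cite{BCV}. When $\alpha>0$, an analysis of G\'omez-Serrano, Ionescu and Jia suggests that a forward cascade defeats this approach, see \cite[Section 3]{IJ4} and the account in \cite[Section 1.4]{CFMS}. The latter paper asks whether some smooth steady state has a whole neighborhood of data that produce global solutions.

Our purpose is to obtain such neighborhoods, within a symmetry class, around compactly supported vortices that are classical solutions. A radial function $\Theta$ is a steady solution, and we write its velocity as $\Omega_\Theta(r)x^\perp$, where $r=|x|$. For $s>1$ and $\ell\geqslant1$ we set
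\[
\|F\|_{G^s_\ell}\triangleq\sup_{n\geqslant0}\ \ell^{-n}(n!)^{-s}\|\nabla^nF\|_{L^\infty}.
\]
A function is Gevrey if such a bound holds locally. Let $B_b$ be the open disc of radius $b$ centered at the origin, with $\overline{B_b}\subset\mathbf D$, and let $\beta\in(1+\alpha,2)$. We consider radial vortices $\bar\theta$ such that
\begin{enumerate}[(H1)]
\item $\bar\theta$ has compact support in $B_b$, and $\bar\theta+c_1|x|^\beta$ is Gevrey in $\RR^2$ for some constant $c_1$;
\item $\Omega_{\bar\theta}'(r)\leqslant-c_2\,r^{\beta-\alpha-1}$ for $0<r\leqslant b$, with $c_2>0$.
\end{enumerate}
Examples in both domains, for every $\alpha,\beta$ and $s$, are given in Lemma \ref{lem:ex}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1)$. There exists $s=s(\alpha)>1$ with the following property. Let $\mathbf D=\RR^2$ or $\DD$, and let $\bar\theta$ satisfy {\rm(H1)--(H2)}. There exists $m^*$ such that, for every $m\geqslant m^*$ and $\ell\geqslant1$, one can find $\epsilon_0,C>0$ for which the statements below hold whenever $\theta_0-\bar\theta$ is $m$-fold symmetric, is supported in $\overline{B_b}$, and satisfies
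\[
\epsilon\triangleq\|\theta_0-\bar\theta\|_{G^s_\ell}\leqslant\epsilon_0 .
\]
\begin{enumerate}[\rm(i)]
\item The equation \eqref{gSQG} has a global solution $\theta\in C([0,\infty);C^{1,\beta-1})$, unique among compactly supported Lipschitz solutions. It is $C^\infty$ outside the origin, its support stays in a fixed compact subset of $\mathbf D$, and $\|\nabla\theta(t)\|_{L^\infty}\leqslant C(1+\epsilon t)$.
\item There exists $\theta_\infty\in C^1_c(\mathbf D)$ such that, if $\Omega_\infty$ denotes the angular velocity generated by the angular average of $\theta_\infty$, then
\begin{align}
\big\|\theta\big(t,e^{it\Omega_\infty(|x|)}x\big)-\theta_\infty(x)\big\|_{C^1}&\leqslant C\epsilon\,(1+t)^{-\frac{1-\alpha}{10}},\label{scat}\\
\big\|u(t,x)-\Omega_\infty(|x|)\,x^\perp\big\|_{L^2(\mathbf D)}&\leqslant C\epsilon\,(1+t)^{-(1-\alpha)}.\label{damp}
\end{align}
\item If $\theta_0$ has a strict local extremum at some point other than the origin, then $t^{-1}\|\nabla\theta(t)\|_{L^2}$ has a positive limit as $t\to\infty$.
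\end{enumerate}
\end{theorem}

Some comments are in order.

\begin{remark}
In the plane these solutions have finite energy and compact support, and there is no boundary, force or imposed flow: the shear is produced by the vortex itself. They belong to $H^\sigma$ for all $\sigma<1+\beta$, so they lie in the standard well-posedness classes. The perturbation may cover the center of the vortex. We know of no earlier result giving global regularity for all small perturbations, even within a symmetry class, of a compactly supported steady state of \eqref{gSQG} with $\alpha>0$.
\end{remark}

\begin{remark}
By \eqref{damp}, every time periodic or quasi-periodic solution covered by the theorem is radial and stationary. This contrasts with radial patches, from which $m$-fold V-states bifurcate for all large $m$ \cite{HH,HXX}. The hypothesis of {\rm(iii)} is met, for instance, by adding small bumps outside the support of $\bar\theta$.
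\end{remark}

\begin{remark}
The theorem has three limitations. The symmetry $m$ must be large, the Gevrey order is close to $1$, and the vortex is not $C^2$ at its center, although $\beta$ may be arbitrarily close to $2$. Thus the question of \cite{CFMS} is not answered here for $C^\infty$ vortices. For $\beta<2$, the shear and the nonlocal linear term have the same size $r^{\beta-\alpha}$ near the origin, and a large $m$ makes the second one a perturbation. For $\beta=2$ their sizes are $r^2$ and $r^{2-\alpha}$, and our argument does not apply.
\end{remark}

Let us describe the proof informally. As in \cite{BM,IJ2}, we use the angular velocity as radial coordinate. We set $v=\Omega(0)-\Omega(r)=e^\rho$, so that in a rotating frame the main part of the equation is $\partial_t+v\partial_\vartheta$.

The first difficulty is the Orr resonance. At time $t\approx T$, most of the perturbation has radial frequency of order $T$ and generates a stream function of size $T^{\alpha-2}$, while the components of low frequency have no such gain. Bedrossian and Masmoudi give these components a larger weight. For $\alpha>0$, a direct estimate of their forcing is then too large. We use a cancellation. Two waves that produce a low frequency have almost opposite wave vectors, and the symbol of the Green operator is even to leading order, so their two mutual interactions nearly cancel. This is the commutator structure behind Resnick's weak solutions \cite{Re}. Here it gains a power of $T$, which lets us work with the simple weight \eqref{defM}.

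The second difficulty is the center. The region $v\lesssim1/t$ has not yet been sheared at time $t$, and the velocity it induces elsewhere does not oscillate with the spiral. One should therefore not expect uniform Gevrey bounds with respect to the usual field $X=\partial_\rho+tv\partial_\vartheta$ (see \cite{WZZ} for its use in linear damping). We apply $X$ only eight times. Gevrey regularity is measured with the scaling field $\Gamma=t\partial_t-\partial_\rho$, in the spirit of Klainerman's method \cite{Kl}, and the equation itself converts $\Gamma$ into $X$. The nonlocal linear term is absorbed by a bounded multiplier of the type used by Zillinger \cite{Zi}. The idea of using a large symmetry to make this term small near a power-law vortex appears in the work of Elling \cite{El}.

Finally, the radial part of the solution changes with time. We freeze it on intervals $[T,LT]$ and update it by an average in time, which turns regularity in $\Gamma$ into regularity in $\rho$.

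Section \ref{sec:tools} collects some tools. In Section \ref{sec:eq} we derive the equation of the perturbation, whose terms are estimated in Section \ref{sec:est}. Section \ref{sec:energy} contains the energy estimate on one time interval, and Section \ref{sec:proof} the proof of Theorem \ref{thm:main}. Three auxiliary lemmas are proved in the Appendix.

\medskip
\noindent\textbf{Notation.}
\begin{enumerate}[$\bullet$]
\item We set $a=2-\alpha$, $\nu=\beta-\alpha\in(1,2)$ and $\gamma=\frac{1-\alpha}5$. Since $a=1+5\gamma$ and $\gamma<\frac15$,
\begin{equation}\label{gam}
(1-2\gamma)a\geqslant1+\gamma .
\end{equation}
\item $N_0$ is a large absolute integer, and $\delta>0$ is a sufficiently small absolute multiple of $\gamma$. We take $s=1+\delta$ and $M=2+6/\delta$.
\item Until Section \ref{sec:end}, $C$ denotes constants depending only on $\alpha$, $\beta$, $b$ and $\bar\theta$. In particular they do not depend on the parameters $m,L,T,\Lambda,\Lambda_*$ used below. The constant in $A\lesssim B$ may also depend on $L$. We write $A\preceq B$ if $A\lesssim T^{c\delta}B$ with an \emph{absolute} constant $c$. The number $\delta$ is chosen so that $c\delta\leqslant\gamma/8$ for the finitely many $c$ that occur.
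\item For a function $F$, $\mean F$ is the angular average and $F_{\neq}=F-\mean F$. For a number or a vector, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.
\end{enumerate}

\section{Tools}\label{sec:tools}

\subsection{Gevrey bounds}
For $\Lambda\geqslant1$ and an integer $N\geqslant0$, we set
\[
[c]_{\Lambda,N}\triangleq\sup_{n\geqslant0}\ \Lambda^{-(n-N)_+}(n!)^{-s}\|\nabla^nc\|_{L^\infty}.
\]
Bounds of the form $[c]_{C\Lambda,N}\leqslant C$ are preserved, with a larger $C$ independent of $\Lambda$, by products, by composition with a fixed Gevrey function, and by changes of variables $\Psi$ with $[\nabla\Psi]_{C\Lambda,N}\leqslant C$. In one dimension the last condition passes to $\Psi^{-1}$ if $\Psi'\geqslant1/C$. For $N=0$ these are the classical properties of Gevrey classes \cite{Ro}, applied to $c(\cdot/\Lambda)$ and $\Lambda\Psi(\cdot/\Lambda)$. The general case follows by first differentiating $N$ times.

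If $F$ is Gevrey near a closed disc centered at $0$ and vanishes to order $j$ at $0$, then on this disc, in polar coordinates $(r,\varphi)$,
\begin{equation}\label{bGev}
|(r\partial_r,\partial_\varphi)^nF|\leqslant C_F^{n+1}(n!)^s\,r^j .
\end{equation}
For fixed $\ell$, this bound is linear in the $G^s_\ell$ norm. Indeed, the linear vector fields $x\cdot\nabla$ and $x^\perp\cdot\nabla$ preserve the order of vanishing, so \eqref{bGev} follows from Taylor's formula.

\subsection{Green function and radial vortices}
Let $K(x,x')$ be the kernel of $(-\Delta)^{-a/2}$ on $\mathbf D$. It is invariant under simultaneous rotations of $x$ and $x'$. The splitting below is proved in \cite[Lemma 2.3]{HXX} with a $C^\infty$ remainder; we need analyticity. The next three lemmas are proved in the Appendix.

\begin{lemma}\label{lem:green}
We have $K(x,x')=c_\alpha|x-x'|^{-\alpha}+K_1(x,x')$, where $c_\alpha>0$ and $K_1$ is real analytic in $\mathbf D\times\mathbf D$. In the plane, $K_1=0$.
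\end{lemma}

\begin{lemma}\label{lem:ex}
Let $\phi\geqslant0$ be a compactly supported Gevrey function on $[0,\infty)$, equal to $1$ near $0$, and let
\[
\bar\theta(x)=\int_{|x|^2}^\infty\big(y-|x|^2\big)\,y^{\frac\beta2-2}\phi(y)\,\dd y .
\]
In the plane, $\bar\theta$ satisfies {\rm(H1)--(H2)} for every $B_b$ containing its support. In the disc, $\bar\theta(\cdot/\lambda)$ satisfies {\rm(H1)--(H2)} with radius $\lambda b$, for all small $\lambda>0$.
\end{lemma}

For a radial function $\Theta$ we set $w_\Theta=\Omega_\Theta(0)-\Omega_\Theta$. We fix $d>0$ such that $\overline{B_{b+3d}}\subset\mathbf D$ and (H2) holds on $(0,b+3d]$ with a smaller $c_2$.

\begin{lemma}\label{lem:back}
As functions of $\log r\in(-\infty,\log(b+3d)]$, both $r^{1-\beta}\bar\theta'$ and $r^{-\nu}w_{\bar\theta}$ have derivatives of order $n$ bounded by $C^{n+1}(n!)^s$.
\end{lemma}

\subsection{Singular kernel integrals on the cylinder}\label{sec:cyl}
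We work on $\TT\times\RR\ni(\vartheta,\rho)$, with Lebesgue measure and dual variables $(k,\zeta)$. We write $\|\cdot\|$ for the $L^2$ norm, $v=e^\rho$ and $p=\langle(k,\zeta)\rangle$. Consider operators
\[
PF(\vartheta,\rho)=\int_{\TT\times\RR}\big(\kappa(\rho,y)+\kappa_0(\rho,y_2)\big)F(\vartheta-y_1,\rho-y_2)\,\dd y
\]
whose kernel vanishes unless $\rho$ and $\rho-y_2$ are less than a fixed constant $\rho_0$. We write $[P]\leqslant c$ if, for $i,j\leqslant N_0$ and $|y_1|\leqslant\pi$,
\begin{align}
|\partial_\rho^i\nabla_y^j\kappa|&\leqslant c\,|y|^{-\alpha-j}e^{-(M+20)|y_2|},\qquad
|\partial_\rho^i\partial_{y_2}^j\kappa_0|\leqslant c\,e^{-(1-\frac\nu2)|y_2|},\label{K1}\\
\big|\partial_\rho^i\nabla_y^j\big(\kappa(\rho,y)-\kappa(\rho,-y)\big)\big|&\leqslant c\,|y|^{1-\alpha-j}\qquad\text{for }|y|\leqslant1.\label{K2}
\end{align}
The part $\kappa_0$ acts only on the mode $k=0$. We denote by $\partial_\rho P=[\partial_\rho,P]$ the operator whose kernel is differentiated in $\rho$.

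We shall use the following standard fact. Let $q>0$. If a function decays exponentially together with its derivatives, and its derivatives of order $j\leqslant q+1$ are $O(|y|^{q-2-j})$, then
\begin{equation}\label{FT}
\text{its Fourier transform is }O(p^{-q}).
\end{equation}
To see this, cut the integral at $|y|=1/p$ and integrate by parts in the outer region.

We say that $\sigma(\rho,k,\zeta)$ is a symbol of order $-q$ if $|\partial_\rho^i\partial_\zeta^j\sigma|\leqslant Cp^{-q-j}$, and if for $k\neq0$ it extends holomorphically, with the same bounds, to a strip containing $|\mathrm{Im}\,\zeta|\leqslant M+1$. Only an absolute number of derivatives will be used, and $N_0$ is taken larger than this number. The operator $\Op(\sigma)$ sends $e^{i(k\vartheta+\zeta\rho)}$ to $\sigma e^{i(k\vartheta+\zeta\rho)}$. For $t\geqslant0$ we introduce the commuting vector fields
\[
X=\partial_\rho+tv\partial_\vartheta,\qquad Y=(X,\partial_\vartheta).
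\]

\begin{lemma}\label{lem:sym}
Let $[P]\leqslant1$.
\begin{enumerate}[\rm(i)]
\item $P$ has a symbol $\sigma$ of order $-a$, and on the nonzero modes $v^cPv^{-c}=\Op(\sigma(\rho,k,\zeta+ic))$ for $|c|\leqslant M+19$.
\item For $j\leqslant8$ we have $Y^jP=\sum_{j'\leqslant j}P_{j'}Y^{j'}$, where the $P_{j'}$ have symbols of order $-a$ that do not depend on $t$. The same holds for $vPv^{-1}$ on the nonzero modes. It also holds, with order $1-a$, for these operators composed with $\partial_\rho$ or $\partial_\vartheta$.
\item If $\sigma$ has order $-q$, $0\leqslant q\leqslant 2$, and if $h>0$ satisfies $h(k,\zeta)\leqslant Ch(k,\zeta')\langle\zeta-\zeta'\rangle^4$, then, viewing $h$ and $p$ as Fourier multipliers,
\[
\|h\,\Op(\sigma)F\|\leqslant C\|hp^{-q}F\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:sym}]
Statement (i) follows from \eqref{FT} applied to $y_2^je^{cy_2}\partial_\rho^i\kappa$ and to $y_2^j\partial_\rho^i\kappa_0$. For (ii), let $\sigma_1=\sigma(\rho,k,\zeta+i)-\sigma(\rho,k,\zeta)$ if $k\neq0$, and $\sigma_1=0$ if $k=0$. The order of $\sigma_1$ is lower by one than that of $\sigma$. Since $tv\partial_\vartheta=X-\partial_\rho$, we get from (i)
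\[
X\,\Op(\sigma)=\Op(\sigma+\sigma_1)X+\Op(\partial_\rho\sigma-i\zeta\sigma_1).
\]
We iterate this identity, losing one unit in the width of the strip each time. Statement (iii) is the Calder\'on--Vaillancourt theorem \cite{CV} with a temperate weight, applied for each $k$.
\end{proof}

\section{Equation of the perturbation}\label{sec:eq}

\subsection{Coordinates adapted to a radial profile}
A radial function $\Theta$ supported in $\overline{B_{b+d}}$ is called \emph{admissible at scale} $\Lambda_*\geqslant1$ if $\mathsf d_{\Lambda_*}(\Theta,\bar\theta)\leqslant\epsilon_*$, where
\[
\mathsf d_{\Lambda}(\Theta_1,\Theta_2)\triangleq\big[r^{1-\beta}(\Theta_1-\Theta_2)'\big]_{\Lambda,3N_0}+\big[r^{-\nu}(w_{\Theta_1}-w_{\Theta_2})\big]_{\Lambda,3N_0}.
\]
The seminorms are taken in the variable $\log r\leqslant\log(b+3d)$. By (H2) and Lemma \ref{lem:back}, we can fix $\epsilon_*>0$ so small that $w_\Theta$ and $rw_\Theta'$ are comparable to $r^\nu$. Then
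\[
v=e^\rho=w_\Theta(r)
\]
defines a new radial coordinate. We write $r=R(\rho)$ and $J=1/(RR')$, so that $J$ is comparable to $r^{-2}$.

Let $\theta$ be an $m$-fold symmetric solution with $m\geqslant3$, and let $\psi=(-\Delta)^{-a/2}\theta$. The origin is at rest, and the angular velocity there is $\omega(t)=-\frac12\Delta\psi(t,0)$. We set
\[
\vartheta=\int_0^t\omega(t')\,\dd t'-\varphi,\qquad \psi^\sharp[\theta]=\psi-\psi(0)-\tfrac14r^2\Delta\psi(0).
\]
With $\{F,G\}=\partial_\rho F\,\partial_\vartheta G-\partial_\vartheta F\,\partial_\rho G$, the equation \eqref{gSQG} becomes $\partial_t\theta+J\{\psi^\sharp[\theta],\theta\}=0$. Moreover $J\partial_\rho\psi^\sharp[\Theta]=v$. Hence $f=\theta-\Theta$ solves
\begin{equation}\label{eq:f}
D_tf+v\,\mathsf C\,\partial_\vartheta f+\cN(f,f)=0,\qquad D_t\triangleq\partial_t+v\partial_\vartheta .
\end{equation}
Here $\mathsf CF=-v^{-1}\partial_\rho\Theta\,J\psi^\sharp[F]$ for $F$ of zero angular average, and
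\begin{equation}\label{defN}
\cN(F,G)=\big\{P_1(v^{-2}F),G\big\}+P_2(v^{-2}F)\,\partial_\vartheta G,
\end{equation}
where
\[
J\psi^\sharp[F]=v\,P_0(v^{-2}F),\qquad P_1=vP_0,\qquad P_2=-(J'/J)P_1 .
\]
Replacing $\partial_\rho$ by $X$ does not change the bracket. Therefore
\begin{equation}\label{defV}
\cN(F,G)=V[F]\cdot YG,\qquad V[F]=\big(-\partial_\vartheta P_1,\ XP_1+P_2\big)(v^{-2}F).
\end{equation}

From now on the kernel of $\psi^\sharp$ in these operators is multiplied by $\chi_b(r)\chi_b(r')$, where $\chi_b$ is a Gevrey function equal to $1$ near $[0,b+d]$ and supported in $[0,b+2d)$. This does not affect solutions supported in $\overline{B_{b+d}}$. In all cases, $\Theta+f$ is transported by $D_t+V[f]\cdot Y$. Unless a Fourier multiplier has been applied to them, the functions on the cylinder are $m$-fold symmetric and supported in $\rho\leqslant\rho_0$.

\begin{lemma}\label{lem:ker}
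Let $m>m_1\triangleq\lceil2M\rceil+50$ and let $\Theta$ be admissible at scale $\Lambda_*$. On $m$-fold symmetric functions, each $P\in\{\mathsf C,P_0,P_1,P_2\}$ is given by a kernel such that
\[
[\partial_\rho^nP]\leqslant C(C\Lambda_*)^n(n!)^s,\qquad n\geqslant0 .
\]
Without the cutoffs, the same kernel bounds hold for $r,r'\leqslant b+3d$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ker}]
Let $\chi_0$ be a Gevrey function of $\log(r/r')$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi$ and $\Pi_0$ be the projections onto the modes $|k|\leqslant m_1$ and $k=0$ in the angle $y_1$ between $x$ and $x'$. Since $m>m_1$, the kernels $\Pi K$ and $\Pi_0K$ act in the same way. Thus $\psi^\sharp$ has the kernel $K^\flat+K^0$, where
\[
K^\flat=K-(1-\chi_0)\Pi K,\qquad K^0=(1-\chi_0)\Pi_0K-K(0,x')-\tfrac14r^2\Delta_xK(0,x').
\]
The kernel $K^0$ does not depend on $y_1$, so it does not contribute to $\mathsf C$. Let $r_<$ and $r_>$ be the smaller and the larger of $r,r'$. We expand $|x-x'|^{-\alpha}$ in powers of $r_</r_>$, and we apply \eqref{bGev} to $K_1$. This gives
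\[
|K^\flat|\leqslant Cr_>^{-\alpha}(r_</r_>)^{m_1}\quad\text{if }|\log(r/r')|\geqslant2,\qquad
|K^0|\leqslant C(r')^{-\alpha}\min\big\{(r/r')^2,(r/r')^4\big\}.
\]
The derivatives of order $n$ in $(\log r,\log r',y_1)$ satisfy the same bounds multiplied by $C^n(n!)^s$.

The area element is $J^{-1}\dd\vartheta\,\dd\rho$. Hence, in $\mathsf C$ the kernel $K^\flat$ is multiplied by a factor $O(r^\alpha(r'/r)^2)$. In $P_0$ both kernels are multiplied by a factor $O((r')^\nu(r'/r)^{2+\nu})$. Since $\alpha<\nu<2$, we obtain the exponential decay in \eqref{K1}, with $\kappa$ coming from $K^\flat$ and $\kappa_0$ from $K^0$.

For bounded $y_2$, with $r=R(\rho)$ and $r'=R(\rho-y_2)$, we have
\[
|x-x'|^2=4rr'\Big(\sinh^2\big(\tfrac12\log\tfrac r{r'}\big)+\sin^2\tfrac{y_1}2\Big),\qquad \log\tfrac r{r'}=y_2\int_0^1(\log R)'(\rho-\tau y_2)\,\dd\tau .
\]
Therefore
\[
\kappa=e_1(\rho,y_2)\big(e_2(\rho,y_2)\,y_2^2+\sin^2\tfrac{y_1}2\big)^{-\frac\alpha2}+e_3(\rho,y),
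\]
where $e_2\geqslant1/C$ and $[e_i]_{C\Lambda_*,2N_0+1}\leqslant C$. This proves \eqref{K1}. If $e_1$ and $e_2$ are frozen at $y_2=0$, the first term is even in $y$, which proves \eqref{K2}. The bounds for $\partial_\rho^n$ follow from the stability of Gevrey bounds, after factoring out $(y_2^2+\sin^2\frac{y_1}2)^{-\alpha/2}$.
\end{proof}

\subsection{Local theory}\label{sec:local}
The operators $\nabla P_1$, $P_2$ and $v\mathsf C\partial_\vartheta$ have order at most $1-a<0$, and the last one can be conjugated by $v^M$. Thus \eqref{eq:f} is a transport equation whose velocity is at least as regular as $f$. In the usual Sobolev spaces $W^{n,2}$ of the cylinder, the classical commutator estimate gives
\[
\tfrac{\dd}{\dd t}\|v^{-M}f\|_{W^{n,2}}\leqslant C_{n,\Theta}\big(1+\|v^{-M}f\|_{W^{3,2}}\big)\|v^{-M}f\|_{W^{n,2}},\qquad n\geqslant3 .
\]
By Friedrichs' method, data with $v^{-M}f\in\bigcap_nW^{n,2}$ generate a unique solution in this space. It is smooth in time, and it continues as long as $\|v^{-M}f\|_{W^{3,2}}$ stays bounded. While its support remains in $\overline{B_{b+d}}$, the function $\Theta+f$ gives a solution of \eqref{gSQG}. This solution is continuous in time with values in $C^{1,\beta-1}$ and smooth outside the origin.

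Uniqueness among compactly supported Lipschitz solutions follows from an $L^2$ estimate for the difference, since $\theta\mapsto u$ is bounded from $L^2_{\rm comp}$ to $L^2$.

\subsection{The differentiated equation}
Let $L\geqslant2$, let $T$ be large in terms of $L$, and let $0\leqslant t\leqslant LT$. We use the three commuting fields
\[
Z=\big(\Gamma,\ \partial_\vartheta,\ T^{-1-\gamma/2}\partial_\rho\big),\qquad \Gamma=t\partial_t-\partial_\rho .
\]
Since $\Gamma(tv)=0$, we have
\begin{equation}\label{comm}
[\Gamma,tD_t]=0,\qquad [Y,D_t]=0,\qquad X=tD_t-\Gamma .
\end{equation}
Let $f_n=Z^nf$ be the tensor of all derivatives of order $n$. Norms of tensors are taken in $\ell^2$ over the components. We multiply \eqref{eq:f} by $t$, apply $Z^n$ and divide by $t$. This gives
\begin{equation}\label{eq:fn}
D_tf_n+\mathcal L_n+\mathcal S_n+\cN_n=0,
\end{equation}
where
\begin{gather*}
\mathcal L_n=\sum_{l=0}^n\binom nl v\,\mathsf C^{(l)}\partial_\vartheta f_{n-l},\qquad
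\mathcal S_n=\sum_{l=1}^n\binom nlT^{-l(1+\gamma/2)}\,v\,\partial_\vartheta f_{n-l},\\
\cN_n=\sum_{i+j+l=n}\frac{n!}{i!\,j!\,l!}\,\cN^{(l)}(f_i,f_j).
\end{gather*}
Each combinatorial factor stands for that number of terms, which differ by a permutation of the tensor indices. The term $\mathcal S_n$ comes from the third field acting on $tv$. The form $\cN^{(l)}$ is given by \eqref{defN} with operators $P_1^{(l)},P_2^{(l)}$. By Lemma \ref{lem:ker} and identities such as $[\Gamma,tP]=t(P-\partial_\rho P)$, there is a constant $A_0=C\geqslant1$ such that
\begin{equation}\label{coef}
[\mathsf C^{(l)}]+[P_1^{(l)}]+[P_2^{(l)}]\leqslant C\,2^{-l}(A_0\Lambda_*)^l(l!)^s .
\end{equation}

\section{Estimates of the linear and nonlinear terms}\label{sec:est}

Let $\|F\|_{H^l}^2=\sum_{j\leqslant l}\|Y^jF\|^2$. This is the usual Sobolev norm in the coordinates $(z,\rho)$, where $z=\vartheta-tv$, so the product laws and embeddings hold uniformly in $t$. We introduce the Fourier multiplier
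\begin{equation}\label{defM}
\cM(k,\zeta)=T^{(1-\gamma)a}\big(T^{2\gamma}+k^2+\zeta^2\big)^{-\frac a2}
\end{equation}
and the norms
\[
\|F\|_l^2\triangleq\sum_{j\leqslant l}\Big(\|v^{-M}Y^jF\|^2+\|\cM Y^jF\|^2\Big).
\]
We refer to the two sums as the weighted part and the $\cM$-part. Set $\mu=T^{-1-\gamma}$. By \eqref{gam},
\begin{equation}\label{Mprop}
p^{-a}\leqslant\mu\,\cM,\qquad p\,\cM\leqslant T^2,\qquad p\,\cM\leqslant T^{1-\gamma}(1+\cM).
\end{equation}
The norm $\|\cM F\|$ is a negative Sobolev norm with a parameter. By duality, and interpolation between the orders $0$ and $2$, it is stable under multiplication by $C^2$ functions and under $C^3$ changes of variables. The constants are polynomial in the corresponding norms and independent of $T$.

Let $\chi=\chi(T^\delta v)$ be a smooth cutoff, equal to $0$ for $v\leqslant\frac12T^{-\delta}$ and to $1$ for $v\geqslant T^{-\delta}$. The choice of $M$ makes the center negligible in all unweighted estimates:
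\begin{equation}\label{core}
\|v^{-2}(1-\chi)F\|_{H^l}\leqslant CT^{-6}\|F\|_l .
\end{equation}

\subsection{Linear estimates}

\begin{lemma}\label{lem:lin}
Let $[P],[P_1],[P_2]\leqslant1$ and $0\leqslant t\leqslant LT$.
\begin{enumerate}[\rm(i)]
\item For $l\leqslant7$, the field \eqref{defV} satisfies
\[
\|V[F]\|_{H^l}\lesssim\|v^{-2}F\|_{H^{l+1}},\qquad \|V[F]\|_{H^l}\preceq\mu\|F\|_{l+1},\qquad \|V[F]\|_{H^l}\lesssim T\|F\|_l .
\]
If $F$ is radial, then $\|v^{-2}F\|_{H^5}\preceq\mu\|F\|_7$.
\item We have $\|vP\partial_\vartheta F\|_7\leqslant C\|F\|_7$ and $\|tvP\partial_\vartheta F\|_7\leqslant Cm^{1-a}\|F\|_8$.
\item We have $\|[D_t,\cM]F\|\leqslant C\|F\|_0$. If $t\geqslant T$, then
\[
\|\cM F_{\neq}\|\preceq T^{-\gamma}\|F\|_1,\qquad \|[D_t,\cM]F\|\preceq\mu\|F\|_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
\textbf{(i)} Lemma \ref{lem:sym} gives
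\[
\|V[F]\|_{H^l}\lesssim\sum_{j\leqslant l+1}\|p^{-a}(v^{-2}Y^jF)\|,
\]
which implies the first bound. Since $\|\chi v^{-2}\|_{C^2}\lesssim T^{2\delta}$, \eqref{core} yields $\|\cM(v^{-2}G)\|\preceq\|G\|_0$. Together with \eqref{Mprop}, this gives the second bound. It also gives the bound for radial functions, on which $X=\partial_\rho$. For the third bound, write $XP_1=\partial_\rho P_1+t\,\partial_\vartheta vP_1$. Both $\partial_\rho P_1$ and $\partial_\vartheta vP_1$ have negative order.

\textbf{(ii)} Only the modes $|k|\geqslant m$ are involved. By Lemma \ref{lem:sym}, on these modes an operator of order $1-a$ has norm at most $Cm^{1-a}$ for both parts of $\|\cdot\|_0$. This gives the first bound after commuting with $Y^j$. The second one follows in the same way from
\[
tvP\partial_\vartheta F=(vPv^{-1})(X-\partial_\rho)F_{\neq}.
\]

\textbf{(iii)} We have $[D_t,\cM]F=\cM_1(v\partial_\vartheta F)$, where the multiplier $\cM_1=\cM(k,\zeta+i)-\cM(k,\zeta)$ satisfies $|\cM_1|\leqslant C\cM/(T^\gamma+p)$. This gives the first bound. Next,
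\[
\chi F_{\neq}=t^{-1}\chi v^{-1}\partial_\vartheta^{-1}(X-\partial_\rho)F_{\neq}.
\]
The last inequality in \eqref{Mprop} and \eqref{core} then give the bound for $\cM F_{\neq}$. Finally, writing $v\partial_\vartheta F=t^{-1}(X-\partial_\rho)F_{\neq}$, we find
\[
\|[D_t,\cM]F\|\lesssim T^{-1-\gamma}\|\cM XF\|+T^{-1}\|\cM F_{\neq}\|\preceq\mu\|F\|_1 .\qedhere
\]
\end{proof}

\subsection{The cancellation in the nonlinearity}
The next estimate is the main reason why the method works for all $\alpha<1$. The symmetrization in its statement is essential.

\begin{proposition}\label{prop:bil}
Let $\cN$ be given by \eqref{defN} with $[P_1],[P_2]\leqslant1$. For $T\leqslant t\leqslant LT$,
\[
\|\cN(F,G)+\cN(G,F)\|_7\preceq\mu\big(\|F\|_8\|G\|_7+\|F\|_7\|G\|_8\big).
\]
For $0\leqslant t\leqslant T$ the same estimate holds with a constant depending on $T$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:bil}]
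\textbf{Step 1. Reduction.} By \eqref{defV} and the product law, for $c=0$ and $c=M$,
\begin{equation}\label{prod}
\|v^{-c}\cN(F,G)\|_{H^7}\lesssim\|V[F]\|_{H^7}\|v^{-c}G\|_{H^7}+\|V[F]\|_{H^6}\|v^{-c}G\|_{H^8}.
\end{equation}
With Lemma \ref{lem:lin}(i), this settles the weighted part. It also settles the case $t\leqslant T$, since $\cM\leqslant T^2$. For the $\cM$-part, we split $F$ and $G$ by means of $\chi$. The terms containing a factor $1-\chi$ are bounded by \eqref{prod} with $c=0$, \eqref{core} and $\cM\leqslant T^2$. We may therefore assume that $F$ and $G$ are supported in $v\geqslant\frac12T^{-\delta}$. Then so is $\cN(F,G)$, and we can localize the kernels of $P_1v^{-2}$ and $P_2v^{-2}$ to $v,v'\geqslant\frac14T^{-\delta}$.

\textbf{Step 2. Fourier variables.} In this region we use the coordinates $(z,v)$, in which $X=v\partial_v$. Let $\xi=(k,\eta)$ be the dual variables, and put
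\[
\widetilde\xi=(k,\eta-kt),\qquad p(\xi)=\langle\widetilde\xi\rangle,\qquad \fm(\xi)=1+\cM(\widetilde\xi).
\]
The change of variable $\rho\mapsto v$ costs only powers of $T^\delta$. Hence, up to such powers, $\sum_{j\leqslant l}(\|Y^jF\|+\|\cM Y^jF\|)$ is equivalent to $\|\langle\xi\rangle^l\fm\widehat F\|$.

In the variables $(y_1,v-v')$, the localized kernels have compact support and satisfy the singular bound in \eqref{K1} and the bound \eqref{K2}, with a constant $\preceq1$. For \eqref{K2} we use that $y_2=-\log(1-\frac{v-v'}v)$ is odd in $v-v'$ up to a quadratic error. A direct computation now shows that $\cN(F,G)+\cN(G,F)$ is the bilinear operator with symbol
\begin{equation}\label{defS}
S(v;\xi_1,\xi_2)=(k_1\eta_2-k_2\eta_1)\big(\sigma(\widetilde\xi_1)-\sigma(\widetilde\xi_2)\big)+k_2\,\sigma'(\widetilde\xi_1)+k_1\,\sigma'(\widetilde\xi_2).
\end{equation}
Here $\sigma=v\sigma_{(1)}$ and $\sigma'=i(v\partial_v\sigma_{(1)}+\sigma_{(2)})$, where $\sigma_{(j)}(v;\Xi)$ is the symbol of the localized operator $P_jv^{-2}$ in the coordinates $(\vartheta,v)$.

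Let $|\cdot|_*$ be the $C^{12}$ norm in $v$. Both $\sigma$ and $\sigma'$ satisfy
\begin{align}
|\sigma(\Xi)|_*&\preceq\langle\Xi\rangle^{-a},\label{s1}\\
|\sigma(\Xi_1)-\sigma(\Xi_2)|_*&\preceq\langle\Xi_1+\Xi_2\rangle\langle\Xi_2\rangle^{-a-1}\qquad\text{if }|\Xi_1+\Xi_2|\leqslant\tfrac12|\Xi_2|.\label{s2}
\end{align}
Indeed, \eqref{s1} follows from \eqref{FT}. We then apply \eqref{FT} with $q=a+1$ to the odd part of the kernel, and to the kernel multiplied by $v-v'$ or by $e^{iy_1}-1$. This bounds $\sigma(-\Xi)-\sigma(\Xi)$, the derivative of $\sigma$ in the continuous frequency, and its difference in $k$, by $\langle\Xi\rangle^{-a-1}$. To obtain \eqref{s2}, we compare both terms with $\sigma(-\Xi_2)$.

\textbf{Step 3. The symbol bound.} Let $\xi_3=\xi_1+\xi_2$, and write $p_j=p(\xi_j)$ and $\fm_j=\fm(\xi_j)$. Since $S$ is symmetric, we may assume $h\triangleq\langle\xi_2\rangle\leqslant\langle\xi_1\rangle$. We claim that
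\begin{equation}\label{key}
\fm_3\,|S|_*\preceq\mu\,\langle\xi_1\rangle\,h^5\,\fm_1\fm_2 .
\end{equation}
We shall use the bounds
\begin{equation}\label{basic}
|S|_*\preceq\langle\xi_1\rangle h\,(p_1^{-a}+p_2^{-a}),\qquad p_j^{-a}\leqslant\mu\,\fm_j,\qquad \fm(k,\eta)\lesssim\fm(k,\eta')\langle\eta-\eta'\rangle^a .
\end{equation}
There are four cases.

\emph{Case 1: $p_3\geqslant T^{1-\gamma}$.} Then $\fm_3\leqslant2$, and \eqref{key} follows from \eqref{basic}.

\emph{Case 2: $k_2=0$.} Then $\fm_3\lesssim\fm_1h^a$. Also $p_2=h$, so $1\leqslant\mu\,\fm_2h^a$. It remains to use $|S|_*\preceq\langle\xi_1\rangle h$.

\emph{Case 3: $h\geqslant T/2$.} Then $\fm_3\lesssim T^2\lesssim\mu h^4$, and we conclude in the same way.

\emph{Case 4: $p_3<T^{1-\gamma}$, $k_2\neq0$ and $h<T/2$.} Now $|\widetilde\xi_2|\geqslant T/2$, while $|\widetilde\xi_1+\widetilde\xi_2|\leqslant T^{1-\gamma}$. Thus \eqref{s2} applies. We write the last two terms of \eqref{defS} as
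\[
k_2\big(\sigma'(\widetilde\xi_1)-\sigma'(\widetilde\xi_2)\big)+k_3\,\sigma'(\widetilde\xi_2).
\]
Since $|k_3|T\leqslant|\eta_3|+p_3\lesssim\langle\xi_1\rangle p_3$, we obtain
\[
|S|_*\preceq\langle\xi_1\rangle\,h\,p_3\,T^{-a-1}.
\]
On the other hand, as $a>1$,
\[
\fm_3\,p_3\lesssim T^{(1-\gamma)a}\,\frac{p_3}{(T^\gamma+p_3)^a}\leqslant T^{(1-\gamma)a}\leqslant T^{a-\gamma}.
\]
This proves \eqref{key}.

\textbf{Step 4. Conclusion.} The output frequency is $\xi=\xi_3+(0,\tau)$, where $\tau$ is the frequency of $S$ in $v$, and $|\widehat S(\tau)|\lesssim|S|_*\langle\tau\rangle^{-12}$. By \eqref{key} and \eqref{basic},
\[
\langle\xi\rangle^7\fm(\xi)\,|\widehat S(\tau;\xi_1,\xi_2)|\preceq\mu\,\big(\langle\xi_1\rangle^8\fm_1\big)\big(\langle\xi_2\rangle^7\fm_2\big)\langle\xi_2\rangle^{-2}\langle\tau\rangle^{-3}.
\]
The Young and Cauchy--Schwarz inequalities finish the proof.
\end{proof}

\section{Energy estimates}\label{sec:energy}

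Let $\Theta$ be admissible at scale $\Lambda_*$, and let $\Lambda$ satisfy
\begin{equation}\label{Lam}
A_0\Lambda_*\leqslant\Lambda\leqslant T^\delta .
\end{equation}
For $0\leqslant t\leqslant LT$ we set
\[
\Lambda(t)=\Lambda\Big(1+\frac t{LT}\Big),\qquad \sfw_n=\Lambda(t)^{-n}(n!)^{-s},\qquad \sfa_n=\sfw_n\|f_n\|_7,\qquad \sfb_n=\sfw_n\|f_n\|_8,
\]
and we define $E(t)=\|(\sfa_n)\|_{\ell^2}$.

\begin{proposition}\label{prop:energy}
There exists $m^*$, independent of $L$, such that the following holds for $m\geqslant m^*$ and $T$ large enough in terms of $L$. Let $f$ be a solution of \eqref{eq:f} as in Section \ref{sec:local}.
\begin{enumerate}[\rm(i)]
\item If $E(T)\leqslant\varepsilon\leqslant T^\delta$, then $f$ exists on $[T,LT]$. On this interval $E(t)\leqslant3\varepsilon$, and for all $n\geqslant0$,
\begin{equation}\label{extra}
\|f_n\|_8+T^\gamma\|t\partial_t\mean{f_n}\|_7\preceq\varepsilon\,(4\Lambda)^n(n!)^s .
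\end{equation}
\item If $E(0)$ is small enough in terms of $T$, then $f$ exists on $[0,T]$, and $E(t)\leqslant C_TE(0)$ there.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We start with (i). Fix an integer $N>T^{10}+1$. In this proof we replace $\sfa_n$ by $0$ for $n>N$, and $\sfb_n$ by $0$ for $n\geqslant N$. All sums are then finite, and the estimates will be uniform in $N$. We write $|\sfa|_\sigma=\|(\langle n\rangle^\sigma\sfa_n)\|_{\ell^2}$. By continuity, it suffices to work on a time interval where $|\sfa|_0\leqslant4\varepsilon$.

\textbf{Step 1. Leibniz sums.} We have $\sfw_n\binom nj=\sfw_j\sfw_{n-j}\binom nj^{-\delta}$. Define
\[
(\sfc*\sfb)_n=\sum_{l=0}^n2^{-l}\sfb_{n-l},\qquad
\sfq_n(\sfa,\sfb)=\sum_{i+j+l=n}2^{-l}\binom{i+j}i^{-\delta}\sfa_i\sfb_j .
\]
Since $\sum_j\binom nj^{-2\delta}\leqslant C$, the Cauchy--Schwarz inequality gives, for $\sigma\leqslant0$,
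\begin{equation}\label{conv}
|\sfc*\sfb|_\sigma\leqslant2|\sfb|_\sigma,\qquad |\sfq(\sfa,\sfb)|_\sigma\leqslant C|\sfa|_0|\sfb|_\sigma .
\end{equation}
The sum $\cN_n$ is symmetric in its two arguments, so Proposition \ref{prop:bil} applies to it. Together with \eqref{coef}, \eqref{Lam} and Lemma \ref{lem:lin}(ii), it gives, for $n<N$,
\begin{equation}\label{LN}
\sfw_n\|t\mathcal L_n\|_7\leqslant Cm^{1-a}(\sfc*\sfb)_n,\qquad \sfw_n\|\cN_n\|_7\preceq\mu\,\sfq_n(\sfa,\sfb).
\end{equation}
In $\mathcal S_n$ we use $\binom nl\geqslant n$ for $1\leqslant l<n$, and the extra powers of $T$ for $l=n$. We obtain, for all $n\leqslant N$,
\begin{equation}\label{Sn}
\sfw_n\|\mathcal S_n\|_7\lesssim T^{-1-\gamma/2}\langle n\rangle^{-\delta}(\sfc*\sfb)_n .
\end{equation}

\textbf{Step 2. From $\Gamma$ to $X$.} By \eqref{comm} and \eqref{eq:fn},
\[
Xf_n=-\Gamma f_n-t(\mathcal L_n+\mathcal S_n+\cN_n).
\]
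Both $\Gamma f_n$ and $\partial_\vartheta f_n$ are parts of $f_{n+1}$. Hence, for $n<N$,
\[
\sfb_n\leqslant C\sfa_n+C\Lambda\langle n\rangle^s\sfa_{n+1}+C\,\sfw_n\,t\,\|\mathcal L_n+\mathcal S_n+\cN_n\|_7 .
\]
By \eqref{conv}--\eqref{Sn}, the norm $|\cdot|_\sigma$ of the last term is at most $(Cm^{1-a}+T^{-\gamma/4})|\sfb|_\sigma$. It is absorbed when $m$ and $T$ are large. Taking $\sigma=-\frac12-\delta$ and $\sigma=-s$, we get
\begin{equation}\label{bn}
|\sfb|_{-\frac12-\delta}\preceq|\sfa|_{\frac12},\qquad \sfb_n\preceq\langle n\rangle^2|\sfa|_0 .
\end{equation}
In particular, by \eqref{Sn},
\begin{equation}\label{Stot}
\sum_n\sfa_n\sfw_n\|\mathcal S_n\|_7\preceq T^{-1-\gamma/2}|\sfa|_{\frac12}^2 .
\end{equation}

\textbf{Step 3. The energy.} Let $Q(0,\zeta)=1$ and, for $k\neq0$,
\[
Q(k,\zeta)=1+c_a\int_0^{\zeta/k}(1+x^2)^{-\frac a2}\,\dd x,
\]
where $c_a>0$ is chosen so that $|Q-1|\leqslant\frac12$. Put $Q_n=Q$ for $n\leqslant T^{10}$ and $Q_n=1$ otherwise. We define
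\[
\mathcal E=\sum_{n\leqslant N}\ \sum_{j\leqslant7}\ \sum_{\cW\in\{v^{-M},\,\cM\}}\big(Q_nG,G\big)_{L^2},\qquad G=G_{n,j,\cW}=\sfw_n\,\cW\,Y^jf_n .
\]
Then $\frac12|\sfa|_0^2\leqslant\mathcal E\leqslant\frac32|\sfa|_0^2$. By \eqref{comm} and \eqref{eq:fn},
\begin{equation}\label{eq:G}
D_tG=-n\frac{\Lambda'(t)}{\Lambda(t)}G+\sfw_n[D_t,\cW]Y^jf_n-\sfw_n\cW Y^j(\mathcal L_n+\mathcal S_n+\cN_n).
\end{equation}
The first term on the right contributes at most $-\frac1{2LT}\sum_nn\,\sfa_n^2$ to $\mathcal E'$. The term $\mathcal S_n$ is controlled by \eqref{Stot}. Note also that $[D_t,v^{-M}]=0$.

\textbf{Step 4. The orders $n\leqslant T^{10}$.} The transport term $v\partial_\vartheta G$ contributes $(\partial_\vartheta[v,Q]G,G)_{L^2}$ to $\mathcal E'$. We have the exact formula
\[
\partial_\vartheta[v,Q]=v^{\frac12}\,ik\big(Q(k,\zeta+\tfrac i2)-Q(k,\zeta-\tfrac i2)\big)\,v^{\frac12}.
\]
The multiplier in the middle is real. It vanishes for $k=0$, and for $|k|\geqslant m^*$ it equals
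\[
-c_a\int_{-1/2}^{1/2}\Big(1+\frac{(\zeta+iy)^2}{k^2}\Big)^{-\frac a2}\dd y\leqslant-C^{-1}|k|^ap^{-a}.
\]
The total contribution is therefore at most $-C^{-1}\mathcal G$, where
\[
\mathcal G=\sum_{n\leqslant T^{10}}\sum_{j,\cW}\big\||k|^{\frac a2}p^{-\frac a2}\big(v^{\frac12}G_{n,j,\cW}\big)\big\|^2 .
\]

We use $\mathcal G$ to absorb $\mathcal L_n$. By Lemma \ref{lem:sym}(ii) and \eqref{coef}, the contribution of $\mathcal L_n$ is a sum of terms
\[
2^{-l}\big(Q\,\cW\,vP\partial_\vartheta\cW^{-1}G',G\big)_{L^2}=2^{-l}\big(P'\partial_\vartheta(v^{\frac12}G'),v^{\frac12}G\big)_{L^2}.
\]
Here $G'=G_{n-l,j',\cW}$, the operator $P$ has a symbol of order $-a$, and
\[
P'=\big(v^{-\frac12}Qv^{\frac12}\big)\big(v^{-\frac12}\cW v^{\frac12}\big)\big(v^{\frac12}Pv^{-\frac12}\big)\big(v^{\frac12}\cW^{-1}v^{-\frac12}\big).
\]
By Lemma \ref{lem:sym}(i) and (iii), $p^{a/2}P'p^{a/2}$ is bounded on the nonzero modes for both choices of $\cW$. Since $|k|\leqslant m^{1-a}|k|^a$, the sum of all these terms is at most $Cm^{1-a}\mathcal G$. It is absorbed if $m^*$ is large.

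By Lemma \ref{lem:lin}(iii) and \eqref{LN}, the commutator in \eqref{eq:G} and the term $\cN_n$ contribute
\[
\preceq\mu\sum_{n\leqslant T^{10}}\sfa_n\big(\sfb_n+\sfq_n(\sfa,\sfb)\big)\preceq\mu\,T^{10\delta}\,|\sfa|_{\frac12}|\sfb|_{-\frac12-\delta}\preceq\mu\,|\sfa|_{\frac12}^2,
\]
where we used \eqref{conv} and \eqref{bn}.

\textbf{Step 5. The orders $n>T^{10}$.} Here $Q_n=1$, so $v\partial_\vartheta G$ does not contribute. We call a contribution \emph{harmless} if it is bounded by $T^3\sum_{n>T^{10}}\sfa_n\mathsf r_n$ with $|\mathsf r|_0\preceq|\sfa|_0$. Such a contribution is $\preceq T^{-2}|\sfa|_{1/2}^2$.

The term $\mathcal L_n$ and the commutator are harmless, by the first bounds in Lemma \ref{lem:lin}(ii) and (iii). So is the $\cM$-part of $\cN_n$. Indeed, \eqref{Mprop} gives $\|\cM YF\|\lesssim T^3\|F\|$, and Lemma \ref{lem:lin}(i) gives $\sfw_n\|\cN_n\|_{H^6}\lesssim\sfq_n(\sfa,\sfa)$.

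It remains to treat the weighted part of $\cN_n$. By \eqref{defV}, we may write
\[
\cN_n=\sum_{i=0}^n\binom niV_i\cdot Yf_{n-i},\qquad V_i=\sum_{l=0}^i\binom ilV^{(l)}[f_{i-l}],
\]
where $V^{(l)}$ is built from $P_1^{(l)}$ and $P_2^{(l)}$. Let $\sfv_i=\sfw_i\|V_i\|_{H^7}$. By Lemma \ref{lem:lin}(i) and \eqref{bn},
\[
\sfv_i\lesssim T(\sfc*\sfa)_i\quad(i\leqslant N),\qquad \sfv_i\preceq\mu\,\langle i\rangle^2|\sfa|_0\quad(i<N).
\]
For $i=0$, an integration by parts and the usual commutator estimate in $H^7$ bound the contribution by $C\sfv_0\sfa_n^2$, which is harmless. The other terms contribute at most
\[
C\sum_{n>T^{10}}\sfa_n\sum_{i=1}^n\binom ni^{-\delta}\sfv_i\,\sfb_{n-i}.
\]
For $i>n/2$ we use $\binom ni^{-\delta}\leqslant C\langle n-i\rangle^{-4}$, the first bound on $\sfv_i$ and the second bound in \eqref{bn}. This part is harmless. For $1\leqslant i\leqslant n/2$ we have $\binom ni\geqslant\frac ni2^{i-1}$, and hence $\binom ni^{-\delta}\leqslant Cn^{-\delta}\langle i\rangle^{-4}$. By the second bound on $\sfv_i$, this part is
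\[
\preceq\mu\sum_nn^{-\delta}\sfa_n\sum_{i\geqslant1}\langle i\rangle^{-2}\sfb_{n-i}\lesssim\mu\,|\sfa|_{\frac12}|\sfb|_{-\frac12-\delta}\preceq\mu\,|\sfa|_{\frac12}^2 .
\]

\textbf{Step 6. Conclusion.} Collecting the estimates, we obtain for large $T$
\[
\mathcal E'\leqslant-\frac1{2LT}\sum_nn\,\sfa_n^2+T^{-1-\gamma/4}|\sfa|_{\frac12}^2\leqslant2T^{-1-\gamma/4}\mathcal E .
\]
Thus $\mathcal E(t)\leqslant2\mathcal E(T)$ and $|\sfa|_0\leqslant3\varepsilon$. This closes the continuity argument, and by Section \ref{sec:local} the solution exists up to time $LT$. We then let $N\to\infty$. The terms $\mathcal L_n$ and $\mathcal S_n$ have zero angular average, so $\partial_t\mean{f_n}=-\mean{\cN_n}$. Therefore \eqref{extra} follows from \eqref{bn} and \eqref{LN}.

For (ii) we repeat the argument on $[0,T]$. The hypothesis $t\geqslant T$ was used only in Proposition \ref{prop:bil} and in Lemma \ref{lem:lin}(iii). The constant in Proposition \ref{prop:bil} now depends on $T$, but it is multiplied by $|\sfa|_0$, which we may assume as small as needed. For the commutator we use the first bound of Lemma \ref{lem:lin}(iii) at all orders. We obtain $\mathcal E'\leqslant C_T\mathcal E$, and (ii) follows.
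\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Change of the radial profile}
The weight $\cM$ grows with $T$. Before passing to the next interval, we must therefore move the radial part of $f$ into the profile. Fix a Gevrey function $\phi$ supported in $(1,2)$ with $\int\phi(t)\frac{\dd t}t=1$, and set
\[
\Theta^+=\Theta+\int\mean f(t)\,\phi\Big(\frac tT\Big)\frac{\dd t}t .
\]

\begin{lemma}\label{lem:update}
There exists $A\geqslant2$, independent of $L$, with the following property. In the situation of Proposition \ref{prop:energy}{\rm(i)}, assume that $f(t)$ is supported in $\overline{B_{b+d}}$ for $t\in[T,LT]$, and that $T$ is large in terms of $L$. Then
\begin{equation}\label{incr}
\mathsf d_{A\Lambda/A_0}(\Theta^+,\Theta)\leqslant\varepsilon\,T^{-1-3\gamma/4}.
\end{equation}
Assume in addition that $\Theta^+$ is admissible at scale $A\Lambda/A_0$. Let $E^+$ be the norm of $f^+=\theta-\Theta^+$ defined with $(\Theta^+,LT,A\Lambda)$ in place of $(\Theta,T,\Lambda)$. Then $E^+(LT)\leqslant A\varepsilon$.
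\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:update}]
\textbf{Step 1. The new profile.} Let $h=\Theta^+-\Theta$. We write $\partial_\rho=t\partial_t-\Gamma$ and integrate by parts in time:
\[
\partial_\rho^nh=(-1)^n\sum_{j=0}^n\binom nj\int\Gamma^j\mean f\;(t\partial_t)^{n-j}\big(\phi(t/T)\big)\,\frac{\dd t}t .
\]
Hence $\|\partial_\rho^nh\|_7\leqslant C\varepsilon(C\Lambda)^n(n!)^s$. By Lemma \ref{lem:lin}(i),
\[
\|\partial_\rho^n(v^{-2}h)\|_{L^\infty}\preceq\mu\,\varepsilon\,(C\Lambda)^n(n!)^s .
\]
Next, $w_{\Theta^+}-w_\Theta=J\partial_\rho\psi^\sharp[h]=(\partial_\rho-J'/J)\,vP_0(v^{-2}h)$, where $P_0$ is taken without cutoffs. Its kernel is integrable, so Lemma \ref{lem:ker} shows that $v^{-1}(w_{\Theta^+}-w_\Theta)$ satisfies the same bounds as $v^{-2}h$. We return to the variable $\log r$ and use $v^2\leqslant Cr^\beta$ and $\Lambda^{3N_0}\preceq1$. This proves \eqref{incr}, at some scale $C\Lambda$ and hence at all larger scales.

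\textbf{Step 2. The new perturbation in the old coordinates.} Let $F=f-h$ and $\Phi(x)=\int_1^x\phi(x')\frac{\dd x'}{x'}$. For $t\geqslant2T$,
\[
\mean F(t)=\int_T^t\Phi(t'/T)\;t'\partial_{t'}\mean f(t')\,\frac{\dd t'}{t'} .
\]
The fields $Z$ commute with this integration, since the integrand vanishes near $t'=T$. Thus \eqref{extra} gives
\[
\|Z^n\mean F\|_7\preceq T^{-\gamma}\varepsilon\,(C\Lambda)^n(n!)^s .
\]
For $F_{\neq}=f_{\neq}$ we use $E\leqslant3\varepsilon$, Lemma \ref{lem:lin}(iii) and \eqref{extra}. At $t=LT$ we find, for $j\leqslant7$,
\begin{equation}\label{old}
\|v^{-M}Y^jZ^nF\|\leqslant C\varepsilon(C\Lambda)^n(n!)^s,\qquad \|\cM Y^jZ^nF\|\preceq T^{-\gamma}\varepsilon(C\Lambda)^n(n!)^s .
\end{equation}

\textbf{Step 3. The change of coordinates.} The angle $\vartheta$ does not depend on the profile. Hence $f^+=F\circ\Psi$, where $\Psi(t,\vartheta,\rho)=(t,\vartheta,\rho+e(\rho))$. By Step 1, $[e]_{C\Lambda,2N_0}\leqslant T^{-1-\gamma/2}$. Denoting by $Z_3$ the third field, we have
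\begin{align*}
Z(G\circ\Psi)&=(ZG)\circ\Psi+Z\big(T^{1+\gamma/2}e\big)\,(Z_3G)\circ\Psi,\\
X(G\circ\Psi)&=(1+e')\,(XG)\circ\Psi+tv\big(1-(1+e')\exp(e)\big)\,(\partial_\vartheta G)\circ\Psi .
\end{align*}
The first identity is the chain rule for a map whose displacement $T^{1+\gamma/2}e$ has $Z$-derivatives of order $j\geqslant1$ bounded in $C^9$ by $C(C\Lambda)^{j-1}(j!)^s$. The Gevrey composition estimate therefore gives
\[
Z^nf^+=\sum_{j\leqslant n}c_{n,j}(\rho)\,(Z^jF)\circ\Psi,\qquad \sum_{j\leqslant n}\|c_{n,j}\|_{C^9}(C\Lambda)^j(j!)^s\leqslant C'(C'\Lambda)^n(n!)^s,
\]
with $C'$ independent of $L$. In the second identity, the coefficients differ from $1$ and $0$ by $\lesssim T^{-\gamma/2}$ in $C^9$. Composition with $\Psi$ thus changes each part of $\|\cdot\|_7$ by at most a factor $C$.

Finally, replacing $T$ by $LT$ makes $Z_3$ smaller and multiplies $\cM$ by at most $L^2$. This factor is compensated by $T^{-\gamma}$ in \eqref{old}. In the new norms we get $\|Z^nf^+(LT)\|_7\leqslant C\varepsilon(C\Lambda)^n(n!)^s$ with $C$ independent of $L$, and it suffices to take $A$ large.
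\end{proof}

\subsection{Global existence}\label{sec:end}
Fix $L=A^{1/\delta}$, and let $\Theta_0=\mean{\theta_0}$. The function $\Theta_0-\bar\theta$ and its stream function are radial and Gevrey. By \eqref{bGev} and $\nu<\beta<2$, there exists $\Lambda_0\geqslant A_0$, depending on $\ell$, such that $\mathsf d_{\Lambda_0/A_0}(\Theta_0,\bar\theta)\leqslant C_\ell\,\epsilon$.

The function $f(0)=(\theta_0-\bar\theta)_{\neq}$ vanishes to order $m>m_1$ at the origin. At $t=0$, the derivatives $Z^nf$ involve only space derivatives. Hence, after increasing $\Lambda_0$ independently of $T$, \eqref{bGev} gives $E(0)\leqslant C_{\ell,T}\,\epsilon$.

We now fix $T_0$ so large that the preceding results apply for $T\geqslant T_0$, and that $\Lambda_0\leqslant T_0^\delta$. From here on, constants may depend on $\ell$ and $T_0$. Set
\[
T_j=L^jT_0,\qquad \Lambda_j=A^j\Lambda_0\leqslant T_j^\delta .
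\]
For small $\epsilon$, Proposition \ref{prop:energy}(ii) gives a solution on $[0,T_0]$ with $E(T_0)\leqslant C_0\epsilon\leqslant1$.

We then apply Proposition \ref{prop:energy}(i) and Lemma \ref{lem:update} alternately. This produces profiles $\Theta_j$ and perturbations $f^{(j)}=\theta-\Theta_j$ on $[T_j,T_{j+1}]$, with
\[
\varepsilon_j=A^jC_0\epsilon\leqslant C_0\epsilon\,T_j^\delta .
\]
Let us check that the hypotheses persist. By \eqref{incr}, \eqref{extra} and Lemma \ref{lem:lin}(i),
\begin{equation}\label{sum}
\mathsf d_{\Lambda_{j+1}/A_0}(\Theta_{j+1},\Theta_j)+\sup_{[T_j,T_{j+1}]}\Big(\|V[f^{(j)}]\|_{H^7}+\|v^{-2}\mean{f^{(j)}}\|_{L^\infty}\Big)\leqslant C\epsilon\,T_j^{-1-\gamma/2}.
\end{equation}
The bound on $V$ does not use any assumption on the support, and $\|V\|_{H^7}\leqslant C\epsilon$ on $[0,T_0]$. The support is transported by $D_t+V\cdot Y$. Its total radial displacement is therefore $O(\epsilon)$, and it stays in $\overline{B_{b+d}}$. Summing the first term in \eqref{sum} shows that each $\Theta_j$ is admissible at scale $\Lambda_j/A_0$. Hence, for small $\epsilon$, the iteration never stops. By Section \ref{sec:local}, we obtain a unique global solution with the regularity stated in (i).

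\subsection{Asymptotic behavior}
All the $\Theta_j$ have the same value at the origin. By \eqref{sum}, they converge to a profile $\Theta_\infty$. We write $w_j=w_{\Theta_j}$ and $\Omega_\infty=\Omega_{\Theta_\infty}$. For $t\in[T_j,T_{j+1}]$ and $n\leqslant5$,
\begin{equation}\label{lim}
r^{-\beta}|\mean\theta(t)-\Theta_\infty|+r^{-\nu}|(r\partial_r)^n(w_j-w_\infty)|\leqslant C\epsilon\,t^{-1-\gamma/2}.
\end{equation}
The kernel $\Delta_xK(0,x')$ is radial and is $O(|x'|^{-2-\alpha})$. Since $\beta>\alpha$, it follows that
\begin{equation}\label{om}
|\omega(t)-\Omega_\infty(0)|\leqslant C\epsilon\,\langle t\rangle^{-1-\gamma/2}.
\end{equation}

Consider the fluid trajectories in the coordinates $(z_j,\rho_j)=(\vartheta-tw_j,\log w_j)$. On $[T_j,T_{j+1}]$ their velocity is given by the components of $V[f^{(j)}]$. We pass to the limiting coordinates
\[
z=z_j+t(w_j-w_\infty),\qquad \rho=\rho_j+\log(w_\infty/w_j).
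\]
By \eqref{sum} and \eqref{lim}, the velocity in these coordinates is $O(\epsilon\langle t\rangle^{-1-\gamma/2})$ in $C^3$, for all $t\geqslant0$. Its flow $\Phi_t$ is therefore $O(\epsilon)$-close to the identity in $C^2$. It converges in $C^2$ to a diffeomorphism $\Phi_\infty$, at the rate $\epsilon\langle t\rangle^{-\gamma/2}$.

In these coordinates $\theta(t)=\theta_0\circ\Phi_t^{-1}$, and the first two derivatives of $\theta_0$ in $(z,\rho)$ are $O(r^\beta)$. Since $\beta>1$, we obtain convergence in $C^1$ with respect to the Cartesian variables as well. By \eqref{om},
\[
z=t\,\Omega_\infty(r)-\varphi+\text{const}+O(\epsilon\langle t\rangle^{-\gamma/2}),
\]
with an error that depends only on $t$. This proves \eqref{scat}, because $\gamma/2=(1-\alpha)/10$. Moreover, $\theta_\infty$ is the composition of $\theta_0$ with a homeomorphism fixing the origin, and $\mean{\theta_\infty}=\Theta_\infty$.

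The same representation gives $\theta_{\neq}(t)=g(t,\vartheta-tw_\infty(r),r)$, where $g$ has zero angular average and
\[
|g|+|\partial_zg|+|r\partial_rg|\leqslant C\epsilon\,r^\beta .
\]
This proves the gradient bound in (i). Next, we test $\theta_{\neq}$ against a function $h$ and integrate by parts once in $r$. We use the primitive $\partial_z^{-1}g$ and the bounds $w_\infty'\geqslant r^{\nu-1}/C$ and $|w_\infty''|\leqslant Cr^{\nu-2}$. We find
\[
\Big|\int\theta_{\neq}\,h\,\dd x\Big|\leqslant\frac{C\epsilon}t\int_{B_{b+d}}\big(r^{1+\alpha}|\nabla h|+r^\alpha|h|\big)\dd x .
\]
Together with \eqref{lim}, this shows that $F=\theta(t)-\Theta_\infty$ satisfies $\|F\|_{W^{-1,2}}\leqslant C\epsilon\langle t\rangle^{-1}$ and $\|F\|_{L^2}\leqslant C\epsilon$. By interpolation,
\[
\|u(t)-\Omega_\infty x^\perp\|_{L^2}=\big\|(-\Delta)^{-\frac{1-\alpha}2}F\big\|_{L^2}\leqslant C\|F\|_{L^2}^\alpha\|F\|_{W^{-1,2}}^{1-\alpha}\leqslant C\epsilon\,\langle t\rangle^{-(1-\alpha)} .
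\]
In the plane, the frequencies $|\xi|\leqslant1$ are handled by the compact support, which gives $|\widehat F(\xi)|\leqslant C\|F\|_{W^{-1,2}}$ there. This proves \eqref{damp}.

Finally, \eqref{scat} implies that $t^{-1}\|\nabla\theta(t)\|_{L^2}\to\|\Omega_\infty'\partial_\varphi\theta_\infty\|_{L^2}$. If $\theta_0$ has a strict local extremum away from the origin, then so does $\theta_\infty$, which is therefore not radial. Since $\Omega_\infty'<0$ on $(0,b+d]$, the limit is positive. The proof of Theorem \ref{thm:main} is complete.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:green}]
Only the disc needs a proof. We use the formula
\[
(-\Delta)^{-\frac a2}=\frac{2\sin(\pi\alpha/2)}\pi\int_0^\infty\lambda^{\alpha-1}(\lambda^2-\Delta)^{-1}\dd\lambda .
\]
The Dirichlet resolvent has the kernel $\frac1{2\pi}\mathrm K_0(\lambda|x-x'|)-H_\lambda(x,x')$, where $\mathrm K_0$ is the modified Bessel function. The first term integrates to the planar kernel. The function $H_\lambda$ solves $\Delta H_\lambda=\lambda^2H_\lambda$ in each variable, and the maximum principle gives
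\[
0\leqslant H_\lambda(x,x')\leqslant\tfrac1{2\pi}\mathrm K_0\big(\lambda(1-|x'|)\big).
\]
Hence $H_\lambda(x,x')\cos(\sqrt2\,\lambda\tau)$ is harmonic in $(x,x',\tau)\in\DD\times\DD\times\RR$. Its integral against $\lambda^{\alpha-1}\dd\lambda$ converges locally uniformly, so it is harmonic and therefore analytic. Up to a constant factor, $K_1$ is the restriction of this integral to $\tau=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ex}]
Near the origin, $\bar\theta$ is a linear combination of $1$, $r^2$ and $r^\beta$, so (H1) holds. The operator $r^{-1}\partial_r$ maps a radial function in dimension $n$ to a radial function in dimension $n+2$ with the same Fourier transform, up to a constant factor. It therefore intertwines the operators $(-\Delta)^{-a/2}$ in these two dimensions. Since $(r^{-1}\partial_r)^2\bar\theta=4r^{\beta-4}\phi(r^2)$, we get in the plane
\[
-\frac{\Omega_{\bar\theta}'(r)}r=(r^{-1}\partial_r)^2(-\Delta)^{-\frac a2}\bar\theta=c\int_{\RR^6}\frac{|x'|^{\beta-4}\phi(|x'|^2)}{|x-x'|^{6-a}}\,\dd x',\qquad |x|=r,
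\]
with $c>0$. For $r\leqslant b$, the region where $|x'|$ is less than a small multiple of $r$ contributes at least $c'r^{\beta+a-4}=c'r^{\nu-2}$. This is (H2).

For $\bar\theta(\cdot/\lambda)$ in the disc and $r\leqslant\lambda b$, the planar kernel contributes at most $-c'\lambda^{-\beta}r^{\nu-1}$ to the derivative of the angular velocity. The kernel $K_1$ contributes $O(\lambda^2r)$, which is negligible for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:back}]
We write $\bar\theta=-c_1\phi\,r^\beta+F$, where $\phi$ and $F$ are radial Gevrey functions with compact support in $B_b$, and $\phi=1$ near $0$. The stream function of $F$ is Gevrey, and the contribution of $K_1$ is analytic. For these terms the claim follows from \eqref{bGev}, since $\nu<\beta<2$.

Let $\psi=|x|^{-\alpha}*(\phi\,r^\beta)$. Splitting off a small neighborhood of the origin in the convolution shows that $\psi$ is Gevrey for $r>0$. By homogeneity,
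\[
(r\partial_r-\beta-a)\psi=|x|^{-\alpha}*(r^{\beta+1}\phi'),
\]
and the right-hand side is an analytic function of $r^2$ near $0$. Since $\beta+a\in(3,4)$, solving this equation by a power series shows that, near $0$, $\psi$ is a multiple of $r^{\beta+a}$ plus an analytic function of $r^2$. Its contribution to $w_{\bar\theta}$ is thus a multiple of $r^\nu$ plus an analytic function of $r^2$ vanishing at $0$. The lemma follows.
\end{proof}

\end{document}
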